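# Every closed orientable 3-manifold is a summand of a real projective manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed orientable 3-manifold $N$ there is a closed orientable 3-manifold $N'$ such that $N\#N'$ has a real projective structure. In particular, nontrivial connected sums can be projective. This answers a question of Cooper and Goldman.

## 1. Introduction

A real projective structure is an atlas whose transition maps are projective, that is, have vanishing projective Schwarzian derivative. Fox [F] constructs the contact analogue of the Schwarzian and solves the local problem for it: he finds its integrability conditions and recovers the developing map from it. The global problem behind such Schwarzians is uniformization: which closed manifolds carry an atlas with vanishing Schwarzian? We study this problem for real projective structures in dimension three.

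**Previous results.** Orientable 3-manifolds with a Thurston geometry are projective, up to a double cover in the product geometries (Molnár and Thiel; see [CG]). So are some irreducible non-geometric manifolds [B2, BDL]. In the other direction, Cooper and Goldman [CG] proved that $\mathbb{RP}^3\#\mathbb{RP}^3$ is not projective, which also follows from Benoist's work [B1]. They asked whether a connected sum can ever be projective.

Choi [Ch] proved that a closed affine 3-manifold is prime unless it contains certain special solid tori or solid Klein bottles. He observed that attaching such pieces might produce reducible manifolds. To my knowledge, no nontrivial connected sum of closed 3-manifolds was known to be projective.

**Theorem A.** *For every closed connected orientable 3-manifold $N$ there is a closed connected orientable 3-manifold $N'$ such that $N\#N'$ has a real projective structure.*

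Thus any finite list of closed orientable 3-manifolds occurs among the summands of a single projective manifold. Even $\mathbb{RP}^3\#\mathbb{RP}^3$ becomes projective after adding a summand. The statement parallels Kapovich's theorem on conformally flat structures on spin 4-manifolds [K]. We do not control $N'$, and we do not claim that the structures are affine or contact projective.

The main tool is an extension theorem. A *domain* is a connected 3-manifold $U$ with a local diffeomorphism $d:U\to S^3$. Give it the pulled-back round metric, and let $\bar U$ be its completion. Call $U$ **supported** if $\bar U$ is compact and, for every *ideal point* $q\in\bar U\setminus U$, there are

- a neighbourhood $V$ of $q$ in $\bar U$, and
- an open $C^2$ arc through $d(q)$ that has zero geodesic curvature at $d(q)$ and is disjoint from $d(V\cap U)$.

We call this a *supporting arc*. The condition is a variant of Carrière's 2-convexity [Ca].

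**Theorem B.** *Every compact subset of a supported domain has a neighbourhood that embeds projectively in a closed orientable projective 3-manifold.*

We prove Theorem B in §3, using covers of great circle link complements. In §§4–5 we construct a supported domain which, after a modification of the resulting closed manifold, supplies a 2-handle. In §6 we drill tunnels in punctured $N$ to make it supported, and then restore it with these 2-handles.

Some ingredients are borrowed. Gluing along tubes about lines is a real version of Nori's Schottky construction [N]. Cutting and regluing along Hopf tori follows Sullivan and Thurston [ST], and the solid tori we attach are of the kind isolated by Choi. The fibration of great circle link complements is from Walsh [Wa].

## 2. Conventions and quoted results

Our projective structures are modelled on $S^3\subset\mathbb C^2$, with coordinates $(u,v)$ and group $SL(4,\mathbb R)$. Lines are great circles and planes are great spheres.

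Suppose two disjoint, properly embedded, two-sided surfaces have projectively isomorphic neighbourhoods. To **cross-glue** is to cut along both and attach each side of one to the opposite side of the other. The result is again a projective manifold.

We use the loop theorem, Dehn's lemma, and the following results.

**(T1)** The mapping torus of a pseudo-Anosov map of a punctured surface is hyperbolic of finite volume [T].

**(T2)** Let $\hat M$ be a cover of a finite-volume hyperbolic 3-manifold, with $\pi_1\hat M$ finitely generated. Then each compact subset of $\hat M$ embeds in an intermediate finite cover. This is subgroup separability [A, Wi] combined with [S, Lemma 1.4].

**(T3)** Every open orientable 3-manifold immerses in $\mathbb R^3$ [Wh].

**(T4)** Consider a map of graphs of groups that is an immersion of the underlying graphs and is injective on vertex groups. Suppose each source edge group is the full preimage, in each adjacent vertex group, of the target edge group. Then the map is injective on Bass–Serre trees and on fundamental groups. Indeed, the hypotheses make the map of trees locally injective.

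## 3. Proof of Theorem B

Let $K\subset U$ be compact. We may assume that $K$ is connected. We may also assume $U\ne\bar U$, since otherwise $U=S^3$.

### 3.1 A polyhedral neighbourhood

Let $\delta$ be the distance to $\bar U\setminus U$. Fix $0<\epsilon<\pi/2$ with $\delta>\epsilon$ on $K$.

Suppose $\delta(p)=\epsilon$. The open $\epsilon$-ball about $p$ embeds in $S^3$, and one of its radii ends at an ideal point $q$. A supporting arc $\sigma$ at $q$ is tangent to this ball. So, in a suitable orthonormal basis,
$$d(p)=\cos\epsilon\,e_0+\sin\epsilon\,e_1,\qquad \sigma(t)=\cos t\,e_0+\sin t\,e_2+o(t^2).$$
Let $p_t$ be the geodesic through $p$ with $d(p_t)=\cos t\,d(p)+\sin t\,e_2$. For small $t\ne0$,
$$\langle d(p_t),\sigma(t)\rangle=\cos\epsilon+(1-\cos\epsilon)t^2+o(t^2)>\cos\epsilon .$$
If $\delta(p_t)\ge\epsilon$, the segment from $d(p_t)$ to $\sigma(t)$ therefore lifts to $U$. Its endpoint tends to $q$ as $t\to0$, contrary to the choice of $\sigma$. Hence $\delta(p_t)<\epsilon$ for all small $t\neq0$.

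It follows that $p$ is interior to a small tetrahedron in $U\setminus K$ whose four vertices lie in $\{\delta<\epsilon\}$. Cover the compact set $\{\delta=\epsilon\}$ by the interiors of finitely many such tetrahedra. Perturb them so that no four of their face planes in $S^3$ have a common point. Remove their interiors from $\{\delta\ge\epsilon\}$, and let $Z$ be the component containing $K$.

The face planes divide $S^3$ into convex cells. The 1-skeleton $\Xi$ is a union of lines, with three through each vertex. The compact set $Z$ is a union of lifts of closed cells, and it contains no vertex of a tetrahedron.

Let $\Gamma\subset Z$ be the graph of lifted vertices and edges. Call a vertex or open edge *interior* if it lies in $\operatorname{int}Z$. Near a vertex $x$, the set $Z$ is an intersection of half-spaces and complements of quadrants, and these involve disjoint subsets of the three planes through $x$. So there are four cases.

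1. The vertex $x$ is interior.
2. No half-edge at $x$ is interior.
3. $Z$ is a half-space near $x$. One half-edge is interior, and its opposite is not in $\Gamma$.
4. $Z$ is the complement of a quadrant near $x$. Exactly one of the three lines through $x$ is an edge line of a tetrahedron. Each of the other two carries one interior half-edge.

### 3.2 A link of lines

For every cell and every pair of its faces, choose a line through the interiors of both faces. Choose these *piercing lines* generically, so that they miss $\Xi$ and each other.

Let $\mathcal N$ be a regular neighbourhood of $\Xi$, made of small round balls about the vertices and much thinner round tubes about the edges. Take it disjoint from the piercing lines. Also take it so thin that the lifted balls and tubes of non-interior vertices and edges of $\Gamma$ miss $K$.

Number the lines of $\Xi$ as $\ell_1,\ell_2,\dots$, putting the edge lines of the tetrahedra first. We choose a *bundle* of six lines in $\mathcal N$ near each $\ell_j$.

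- Five are equally spaced fibres, at distance $r_j$ from $\ell_j$, of a Hopf fibration containing $\ell_j$. Choose them to miss $\Xi$, and choose successively $r_1\gg r_2\gg\cdots$.
- The sixth, the *core*, is chosen after all of these. It is a generic line very close to $\ell_j$.

All these lines can be taken disjoint. Together with the piercing lines they form a link $\Lambda$.

In a vertex ball, each of the three bundles enters and leaves through two discs, the ends of the adjacent tubes. Say that a strand of another bundle *threads* bundle $j$ if it is not homotopic, relative to its endpoints and in the complement of bundle $j$, into the boundary sphere minus the two discs of bundle $j$.

> $(*)$ In every vertex ball, bundle $j$ is threaded by the cores of the other two bundles and by all strands of later bundles.

To see this, project along the Hopf fibration used for bundle $j$. Another line of $\Xi$ through the vertex projects to an arc through the centre of a tiny regular pentagon, with vertices of the pentagon on both sides. Such an arc cannot be homotoped off the projection of the tube while avoiding those five points. The same holds for all sufficiently close arcs.

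Put
$$\Sigma=\partial\mathcal N,\qquad A=S^3\setminus(\operatorname{int}\mathcal N\cup\Lambda),\qquad B=\mathcal N\setminus\Lambda .$$
The space $A$ is a union of truncated, drilled cells $C$, glued along punctured faces $F$. Write $\Sigma_C=\Sigma\cap C$.

The space $B$ is a union of drilled balls $V_x$ and products $D_e\times[0,1]$, where $D_e$ is a six-punctured disc. Write $S_x=\Sigma\cap V_x$, a sphere with six holes. For a set $J$ of half-edges at $x$, put
$$R_J=S_x\cup\bigcup_{e\in J}D_e\subset\partial V_x .$$

**Lemma 1.**

(a) *For each face $F$ of $C$, the surface $\Sigma_C\cup F$ is $\pi_1$-injective in $C$.*

(b) *$R_J$ is $\pi_1$-injective in $V_x$ if $|J|\le1$, or if $J$ consists of the four half-edges not on the earliest line through $x$.*

(c) *$D_e$ is $\pi_1$-injective in $V_x$. If $J$ contains neither $e$ nor its opposite, the images of $\pi_1R_J$ and $\pi_1D_e$ meet exactly in $\pi_1\partial D_e$.*

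*Proof.* If (a) or (b) fails, the loop theorem gives a compressing disc. It divides the undrilled ball into two balls, each containing a strand. Strands ending in the same hole of the surface lie in the same ball.

In (a), the holes are the faces other than $F$. Any two of them are joined by a strand, and every strand ends in one of them. So all strands lie in one ball, a contradiction.

In (b), choose a bundle $j$ both of whose discs are holes. It lies in one ball, and every strand that threads it lies in the same ball. If $|J|=4$, this accounts for all strands by $(*)$. If $|J|\le1$, each of the other two bundles ends in a hole, so it lies in the same ball as its core. Again all strands lie in one ball.

For (c), forget the other two bundles. The drilled ball becomes $D_e\times[0,1]$, which gives a retraction $\pi_1V_x\to\pi_1D_e$. It sends $\pi_1R_J$ into $\pi_1\partial D_e$. ∎

By (a), $\pi_1\Sigma_C\cap\pi_1F=\pi_1\partial F$ in $\pi_1C$. So (T4) applies to $\Sigma\subset A$. By (b) and (c) with $J=\emptyset$, it also applies to $\Sigma\subset B$. Hence $\Sigma$, $A$ and $B$ are all $\pi_1$-injective in $S^3\setminus\Lambda$.

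### 3.3 Embedding in a cover

Let $Z'$ be the union of the truncated cells of $Z$ with the balls and tubes of the interior vertices and edges. It is a connected neighbourhood of $K$. Put $Z^\circ=Z'\setminus d^{-1}\Lambda$.

**Lemma 2.** *$Z^\circ$ lifts injectively to the cover of $S^3\setminus\Lambda$ with group $d_*\pi_1Z^\circ$.*

*Proof.* Pull back the universal cover of $S^3\setminus\Lambda$ to $Z^\circ$, and let $\hat Z$ be a component. It suffices to show that $\hat Z$ maps injectively to the universal cover.

The universal cover is a tree of closed *chambers*, which are copies of $\tilde A$ and $\tilde B$. They are glued along *walls*, which are copies of $\tilde\Sigma$. We claim:

> Each component of the preimage in $\hat Z$ of a chamber maps injectively, and its image meets each wall in a connected or empty set.

Given the claim, the connected graph dual to the decomposition of $\hat Z$ maps locally injectively to a tree. It therefore maps injectively, and so does $\hat Z$.

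*Chambers $\tilde A$.* Such a chamber is a tree of lifted cells. Since $Z^\circ\cap d^{-1}A$ consists of whole cells glued along whole faces, (T4) shows that the component embeds as the union of the cells of a subtree. By (T4) again, a wall consists of one lift of $\Sigma_C$ in each cell of a subtree. Two subtrees have connected intersection, which proves the claim here.

*Chambers $\tilde B$.* Let $B_\Gamma\subset U$ be the union of the drilled balls and tubes of all of $\Gamma$. Let $\Sigma_\Gamma$ be its part over $\Sigma$, and put $Z_B=Z^\circ\cap d^{-1}B\subset B_\Gamma$. As before, $\tilde B_\Gamma$ embeds in $\tilde B$ as a subtree, and each wall meets it in at most one component of the preimage of $\Sigma_\Gamma$. This gives the injectivity in the claim.

Next we apply (T4) to $Z_B\cup\Sigma_\Gamma\subset B_\Gamma$. Over an interior edge this subspace is the whole tube. Over any other edge of $\Gamma$ it is the boundary annulus. Over an interior vertex it is $V_x$. Over any other vertex it is $R_I$, where $I$ is the set of interior half-edges.

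So we need $R_I$ to be $\pi_1$-injective, with $\pi_1R_I\cap\pi_1D_e=\pi_1\partial D_e$ for each half-edge $e\notin I$ of $\Gamma$. In cases 2 and 3 this is Lemma 1(b),(c). In case 4 the tetrahedron's edge line is the earliest line, so $I$ lies in the four-element set $J$ of Lemma 1(b). For $e\in J\setminus I$, the required equality holds inside the $\pi_1$-injective surface $R_J$. For $e\notin J$, it is Lemma 1(c).

Thus $Z_B\cup\Sigma_\Gamma$ is $\pi_1$-injective in $B_\Gamma$, and the components of its preimage in $\tilde B_\Gamma$ are simply connected. By Mayer–Vietoris, a component of the preimage of $Z_B$ meets a component of the preimage of $\Sigma_\Gamma$ in a connected or empty set. This proves the claim. ∎

### 3.4 Passing to a finite cover

**Lemma 3.** *Every link of lines is contained in a link of lines with hyperbolic complement of finite volume.*

*Proof.* Choose coordinates in which the line $\{u=0\}$ misses the link. The components are then graphs $v=A_iu$ of real $2\times2$ matrices, $1\le i\le k$. Disjoint graphs form a closed pure braid about $\{u=0\}$, and the strands with matrices $A,A'$ have linking number $\operatorname{sign}\det(A-A')$. Call two strands *adjacent* if this sign is positive.

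After linear changes of $u$ and $v$, the upper left entries of the $A_i$ are distinct. For large $R$, the affine functions $t\mapsto\det(\operatorname{diag}(t,R)-A_i)$ are then increasing and have distinct zeros. Choose $t_1<\dots<t_m$, with four in each of the $k+1$ intervals cut out by these zeros. Add the lines with matrices
$$B_j=\operatorname{diag}(t_j,\;R-\epsilon\,\pi(j)),$$
where $\epsilon>0$ is small and $\pi$ is the permutation $2,4,1,6,3,\dots,m,m-3,m-1$.

Adjacency among the $B_j$ is the inversion graph of $\pi$, which is a path. Among the $B_j$, each $A_i$ has at least four neighbours and four non-neighbours, and any two $A_i$ are distinguished by at least four.

Let $I$ be a set of at least two strands such that each strand outside $I$ is adjacent to all or none of $I$. We show that $I$ contains two of the $B_j$. This is clear if $I$ contains two of the $A_i$. If $I$ contains $A_i$ and $B_j$, it contains every $B_{j'}$ adjacent to $A_i$ but not to $B_j$, and there is one with $j'\ne j$.

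In a path with at least four vertices, every proper subset with at least two elements is distinguished by some outside vertex. So $I$ contains all the $B_j$, and then all the $A_i$.

The strands enclosed by a reducing curve would form a proper subset $I$ of this kind, so the braid is irreducible. It is not periodic, because its linking numbers are not all equal. Hence it is pseudo-Anosov, and (T1) applies to the closed braid together with $\{u=0\}$. ∎

Enlarge $\Lambda$ in this way. The conclusion of Lemma 2 persists, because the old cover restricts to a cover of the new complement. The group $\pi_1Z^\circ$ is still finitely generated.

Remove very thin round tubes about $\Lambda$. Enlarge a compact neighbourhood of $K$ inside $Z'$ by adding all lifted meridian discs that meet it. By (T2), the part of this set outside the open tubes embeds in a finite cover of the link exterior.

On every boundary torus met by this part, the meridian lifts to a closed curve. Fill each such torus with the corresponding unbranched cover of the solid tube. The embedding extends over the meridian discs. We obtain a compact projective manifold $W$ containing a neighbourhood of $K$.

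### 3.5 Closing the boundary

In suitable coordinates, each boundary torus of $W$ covers a torus $\{|v|=c|u|\}$, with $W$ on the side $|v|>c|u|$. Let $m$ and $l$ be the classes given by rotating $v$ and $u$ respectively. The cover has a *type*, a finite-index subgroup $L$ of $\mathbb Z^2=\langle m,l\rangle$.

Let $\tau$ exchange $m$ and $l$. The map $(u,v)\mapsto(v/c,\,c'u)$ has positive determinant. It carries the outside of the tube with parameter $c$ to the inside of the tube with parameter $c'$. So a boundary torus of type $L$ can be glued projectively to one of type $\tau L$.

Let $n$ be a common multiple of the indices of the types occurring in $W$. The exterior of three Hopf fibres has first homology freely generated by the meridians $m_1,m_2,m_3$. The fibre class is $f=m_i+l_i=m_1+m_2+m_3$. For each boundary torus of $W$, of type $L$, take the cover of this exterior with deck group $(\mathbb Z^2/\tau L)\oplus\mathbb Z/n$ defined by
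$$m_1\mapsto(m,0),\qquad f\mapsto(m+l,0),\qquad m_2\mapsto(0,1).$$

Over the first torus this cover has $n$ tori of type $\tau L$. All its other boundary tori have type $\langle nm,\,k(m+l)\rangle$, where $k$ is the order of $m+l$ modulo $\tau L$. This type is $\tau$-invariant, because $k$ divides $n$.

Take two copies of each of these covers, and glue their $\tau$-invariant tori to each other. Glue the remaining tori to $2n$ copies of $W$. The result is closed and oriented, which proves Theorem B. ∎

## 4. A saddle sphere with four holes

Call a surface *saddle* if its second fundamental form has determinant $\le0$, and *strictly saddle* if the determinant is negative.

Suppose one side of a surface is designated *outer*. Call a curve on the surface **good** if its normal curvature is nonzero and its tangent lines lie locally on the outer side. Goodness and the strict saddle condition are projectively invariant and $C^2$-open.

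### 4.1 The surface

Use $(\theta,\phi)=(\arg u,\arg v)$ on the Clifford torus $|u|=|v|$, which is strictly saddle. Take the square $[0,2\pi]^2$ and identify its four corners to a point $o$. Each side becomes a circle. Attach a cylinder along each of these circles, continuing the square across that side.

The result is a four-holed sphere mapping to the Clifford torus. The map is an immersion except at $o$. There the total angle is $4\cdot\frac\pi2+4\cdot\pi=6\pi$, so $o$ is a branch point of order three. We now remove it.

Write $u=u_1+iu_2$ and $v=v_1+iv_2$, and use the affine coordinates
$$\Theta=\frac{u_2}{u_1+v_1},\qquad \Phi=\frac{v_2}{u_1+v_1},\qquad n=\frac{v_1-u_1}{u_1+v_1}.$$
The torus is $n=\operatorname{Re}\xi^2$, where $\xi=\Theta+i\Phi$. Parametrize a small neighbourhood of $o$ by $\zeta$, with $\xi=\zeta^3/3$. We arrange that the *first cylinder*, on which $\theta$ increases from $0$, occupies $|\arg\zeta|\le\pi/6$. Its outer side is $|v|>|u|$, the side of larger $n$.

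We make three changes, each with a cutoff depending only on $|\zeta|$.

1. Add $b\operatorname{Re}\zeta^2$ to $n$ near $o$, with $b>0$ so small that the cutoff region stays strictly saddle. Inside that region, $n$ is the real part of a holomorphic function of $\xi$ with second derivative $2-2b\zeta^{-4}$. So away from $o$ the surface is saddle, and strictly so except at the four points $\zeta^4=b$.

2. Choose $r$ with $r^4\ll b$. Delete the term $\operatorname{Re}\xi^2$ on $|\zeta|\le r$, cutting off on $r\le|\zeta|\le2r$. After rescaling, the surface over this annulus is an $O(r^4/b)$ perturbation of the strictly saddle surface $n=\operatorname{Re}\zeta^2$.

3. Choose $0<a\ll r$. Add $-a^2\operatorname{Re}\zeta$ to $\Theta$ and $a^2\operatorname{Im}\zeta$ to $\Phi$, cutting off on $r/2\le|\zeta|\le r$.

On $|\zeta|\le r/2$, rescale $\zeta,\Theta,\Phi,n$ by $a,a^3,a^3,a^2b$. In these *normalized coordinates* the surface is Enneper's:
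$$\Theta=\operatorname{Re}(\zeta^3/3-\zeta),\qquad\Phi=\operatorname{Im}(\zeta^3/3+\zeta),\qquad n=\operatorname{Re}\zeta^2. \tag{1}$$
It is immersed. With $\zeta=s+it$, its second fundamental form is a nonzero multiple of $ds^2-dt^2$. The good directions are those with $ds^2>dt^2$, as one checks on the curve $t=0$ for large $s$.

We have obtained an immersed saddle surface $P$. It is invariant under the isometry
$$(u_1,u_2,v_1,v_2)\mapsto(v_1,v_2,u_1,-u_2),$$
which acts by $\zeta\mapsto i\zeta$ and permutes the four cylinders cyclically. We describe the first end. The other ends, with their outer sides and charts, are its images under this symmetry.

### 4.2 A good curve around each end

Fix a small $\mu>0$. The **floor** is the plane given in normalized coordinates by $\Theta=-\frac23-\frac{\mu^2}{16}$. In the original coordinates it is $\Theta=\Theta_0$, where $\Theta_0=O(a^3)$. We follow the section of $P$ by the floor around the base of the first cylinder.

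*Away from $\zeta=0$.* Before the three changes, the base circle $\theta=0$ is good. Near $o$ it consists of the rays $\arg\zeta=\pm\pi/6$. On these rays
$$\operatorname{Re}\xi^2=-\Phi^2,\qquad \operatorname{Re}\zeta^2=\tfrac12|3\Phi|^{2/3},$$
and both functions are strictly concave for $\Phi\ne0$. So changes 1 and 2 preserve goodness, by openness in their cutoff regions. For small $a$, the floor section is therefore good outside $|\zeta|<r/4$.

*On Enneper's surface, for $s\ge1$.* A level curve of $\Theta$ has direction $i/(\zeta^2-1)$. It is therefore good exactly when
$$2s|t|>|s^2-t^2-1|. \tag{2}$$
On the floor we have $t^2=s^2/3-1-\Theta/s$, with $-1<\Theta<-\frac23$.

The lower bound on $\Theta$ gives $|t|<s$, and hence $2s|t|>t^2\ge t^2+1-s^2$. The upper bound gives $t^2>k(s-1)^2$, where $k=\frac{s+2}{3s}\le1$. Thus $|t|>k(s-1)$, and
$$t^2+2s|t|>k(s-1)(3s-1)\ge s^2-1 .$$
This proves (2).

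*Near $\zeta=1$.* Put $x=n-1$ and $y=\Phi$. The surface (1) is a graph
$$\Theta+\tfrac23=\tfrac14(x^2-y^2)+O(|x|^3+|y|^3),$$
and its outer side is below the graph. Rescale $x,y$ by $\mu$ and the height by $\mu^2$. As $\mu\to0$ the error tends to zero in $C^2$ on compact sets, so it suffices to check the quadratic model.

In the model, the good directions are those with $|dx|>|dy|$. The floor section $y^2-x^2=\mu^2/4$ is good. The two planes $x+\mu=\pm2y$ cut the graph transversally in good arcs. These arcs descend from $(x,y)=(-\mu,0)$ and reach the floor at $(0,\pm\mu/2)$.

Let $\beta$ be the closed curve formed by these two arcs and the long floor arc that joins their lower ends around the cylinder. **All three arcs of $\beta$ are good transverse plane sections.**

Call the two small planar regions between the short arcs and the floor the **shutters**. Call their common edge the **post**.

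### 4.3 The shape of an end

Use the affine chart $w=u_1+u_2>0$, with coordinates
$$X=v/w\in\mathbb R^2,\qquad z=\frac{u_2-\Theta_0(u_1+v_1)}{w}-2 .$$
The floor is $z=-2$. Up to an error that tends to zero with $a$, the Clifford torus is
$$|X|^2=(z+1)^2+(z+2)^2 .$$
Call the line $X=0$ the **axis**. End the cylinder at $z=2$, and let $E\subset P$ be the annulus between $\beta$ and this top circle.

The annulus $E$ is embedded. Indeed, on the part of (1) with $s\ge1$ and above the floor, $\Phi$ has the sign of $t$. Its derivative along level curves of $\Theta$, in the direction $i/(\zeta^2-1)$, is
$$\frac{|\zeta|^4-1}{|\zeta^2-1|^2}>0\qquad(\zeta\ne1).$$
This monotonicity persists through the cutoff regions. So $(\Theta,\Phi)$ is injective on the modified part of $E$ with $s\ge1$, and the unmodified part lies injectively in the Clifford torus. An immersion that is injective on a compact set is injective near it. For small $\mu$, this accounts for the remaining $O(\mu)$-neighbourhood of $\zeta=1$, and shows that the shutters meet $E$ only along $\beta$.

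The four annuli $E$ are disjoint in $P$. We take the modified neighbourhood of $o$ so small that it meets $E$ only in $z<-15/8$.

Fix a large rectangular **box** $|X_1|,|X_2|<R$, $|z|<2$. The union of $E$ and the shutters is an embedded annulus running from the floor to the top of the box. It lies in $\frac12<|X|<6$, and in $|X|<2$ where $z\le-1$. Let $O$ be the region of the box outside this annulus. Near the shutters, $O$ lies in the convex wedge $x+\mu>2|y|$.

The half-plane $X_2=0$, $X_1>0$ contains the post. It meets $E$ only along the curve $t=0$ and its continuation up the cylinder, and this curve stays strictly above the floor. So for some small $h>0$:

> $(**)$ The part of the strip $X_2=0$, $-2<z<-2+h$ between the post and the wall $X_1=R$ lies in $O$.

Property $(**)$ is the purpose of the construction. It will let a segment approach from outside and end on the ideal boundary without crossing $P$.

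### 4.4 A supported domain containing $P$

Thicken $P$ to a thin immersed open collar. Near the four points $\zeta^4=b$, use translation in $n$. On each cylinder above $z=-15/8$, use the tori $|v|=c|u|$. For a thin enough collar, both boundary surfaces are saddle.

At the first end, let $|v|=c|u|$ be the inner boundary torus, and put $\theta_1=\arctan\frac13$. The solid cone
$$|v|\le c\operatorname{Re}(ue^{-i\theta_1})$$
lies inside this torus and touches it along the circle $\theta=\theta_1$, at height about $-7/4$. Its apex is on the axis, at height about $-1/2$.

Add two regions to the collar, attaching them only to the sheet containing $E$:

- the region $O$;
- the part $\theta>\theta_1$ of the box, minus the cone and the axis.

Cut the collar off at the top of the box. Do the same at the other three ends, with a separate box for each. Call the resulting domain $G_0$.

**Lemma 4.** *$G_0$ is supported.*

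*Proof.* The completion is compact by construction. We give a supporting arc at each ideal point.

On a boundary surface of the collar, use the normal section in an asymptotic direction. On a face or edge of a box or shutter, use a segment in that face plane. On the axis, including the apex, use the axis. On the cone, including its circle of tangency, use a generator.

The remaining ideal points lie where the outer boundary of the collar meets the floor or a shutter. These plane sections are close to the arcs of $\beta$, so they are good. The tangent line of such a section locally misses the collar, by goodness. It also locally misses $O$, because it lies in a plane that has $O$ locally on one side. This argument applies at the three corners as well. ∎

## 5. Preparing three ends for capping

We modify three of the four ends of $G_0$, working in the chart $(X,z)$ of each.

Let $\triangle\subset\mathbb R^2$ be an equilateral triangle with centre $p$, and let $0<\eta_0<\eta$. These data define a **band** $D=\partial\triangle\times[-\eta,\eta]$ and a **frame** $Y\subset S^3$. The frame is the union of

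- the two triangles forming $\partial D$;
- the whole great circle containing $\{p\}\times\mathbb R$;
- six half great circles, which start at $(p,\pm\eta_0)$, pass through the vertices of $D$ at height $\pm\eta$, and end at the antipodes of their starting points.

We call the parts of these half circles in the chart *rays*. Every point of $Y$ is interior to a segment contained in $Y$. In the chart, $Y$ meets the plane $z=0$ only at $(p,0)$.

### 5.1 The outer band

Take $p=(3,0)$. Let $\triangle$ have a vertex on the positive $X_1$-axis and contain the disc $|X|\le6$ in its interior. We may assume that the box is wide enough to contain $\triangle$. Choose $2-h/2<\eta_0<\eta<2$, and call the resulting band and frame $D_1$ and $Y_1$.

Delete from $G_0$ the set $\partial D_1$ and the parts of the six rays in the box. Two of the rays lie in the plane $X_2=0$. Prolong these backwards, and delete the prolongations too:

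- prolong the upper one until it meets the axis;
- prolong the lower one until it meets the post.

The prolongations stay in $|z|>2-h$, so the lower one lies in $O$ by $(**)$. The three lower rays lie in $|X|>2$, so they are also in $O$. Thus nothing deleted meets the part of $P$ below $z=0$.

### 5.2 The inner band

Dilate $\triangle$ by the factor $2$ about $p$, and choose heights
$$\eta<\eta_0'<\eta'<2\eta-\eta_0 .$$
This gives a band $D'$ and a frame $Y'$. The rays of $Y_1$ reach the larger triangle at heights $\pm(2\eta-\eta_0)$, so they miss $D'$. The rays of $Y'$ have $|z|>\eta$, so they miss $D_1$.

For small generic $q_0,q_1\in\mathbb R^2$, the map $g(X,z)=(X+q_0+zq_1,\,z)$ satisfies
$$g(D_1\cup Y_1)\cap(D'\cup Y')=\emptyset. \tag{3}$$
Only $gY_1\cap Y'$ needs checking. In homogeneous coordinates $(X,z,w)$, neither frame meets the line $z=w=0$. The pairs of points in $Y_1\times Y'$ with the same ratio $z:w$ form a one-dimensional set. Making such a pair coincide imposes two independent conditions on $(q_0,q_1)\in\mathbb R^4$. So a generic choice avoids all coincidences.

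Put $k(X,z)=(\alpha(X-p),\,z/10)$, with $\alpha>0$ very small, and define
$$D_2=kD',\qquad Y_2=kY',\qquad\gamma=k\circ g .$$
The band $D_2$ lies over a tiny triangle $\triangle_2$ around the axis. It is contained in $|z|<1/4$, so it is above the cone. Its rays start on the axis and stay in $|X|<\frac12$ within the box. The upper rays reach the top of the box, and the lower rays hit the cone. Delete from $G_0$ the set $\partial D_2$ and these six segments. They miss $P$.

The domain is still supported after all these deletions. Each deleted point is interior to a deleted segment, and the old ideal points keep their supporting arcs.

The affine map $\gamma$ has eigenvalues $\alpha,\alpha,1/10$, and preserves both half-spaces bounded by $z=0$. Its fixed point $p_\gamma$ lies in that plane, and $\gamma\triangle\subset\operatorname{int}\triangle_2$.

### 5.3 Two extra spheres

For $i=1,2$, take a new copy $S_i$ of $S^3\setminus Y_i$. Cross-glue it to our domain along the open band $D_i\setminus\partial D_i$, using the identity map.

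The result is still a domain over $S^3$, and it is still supported. Near a point of $\partial D_i$, both sheets omit the same germ of $Y_i$, which contains a supporting segment. At every other new ideal point, $Y_i$ itself supplies one.

Let $Q$ be the boundary of a small regular neighbourhood of $D_1\cup Y_1$ in $S^3$. By (3), we obtain closed surfaces
$$Q_1=Q\subset S_1,\qquad Q_2=\gamma Q\subset S_2$$
that miss the bands. We may assume that $Q$ meets the annulus in $z=0$ between $\partial\triangle$ and $\gamma^{-1}\partial\triangle_2$ transversally, in one circle $\kappa$ parallel to $\partial\triangle$.

The planar annulus between $\gamma\kappa$ and $\kappa$ lifts to an embedded annulus $\mathcal A$ in our domain. It starts on $Q_2$ in $S_2$, enters the box through $D_2$, leaves the box through $D_1$, and ends on $Q_1$ in $S_1$. Its interior misses $Q_1\cup Q_2$, and it meets $P$ in one core circle.

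Let $G$ be the supported domain obtained by making this modification at three ends. The fourth end is unchanged: its part above $z=0$ is a box with the axis removed.

Let $P'\subset G$ be $P$ truncated at $z=0$ in all four ends. It is an embedded four-holed sphere that misses all the surfaces $Q_i$. It meets each of the three annuli $\mathcal A$ in exactly one of its boundary circles, arriving from the side $z<0$.

## 6. Proof of Theorem A

**Drilling.** Let $N_0$ be $N$ minus an open ball. By (T3), we may regard $N_0$ as a compact manifold with polyhedral boundary, immersed in an affine chart $\mathbb R^3\subset S^3$. Every boundary point other than a vertex has a supporting segment.

At each boundary vertex, choose a generic direction pointing out of $N_0$. If the opposite direction also points out, we have a supporting segment. Otherwise, follow the opposite ray through $N_0$ until it first meets the boundary, and call this segment a *needle*. The ray does meet the boundary, because the image of $N_0$ is bounded.

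By genericity, the needles are disjoint and end transversally in the interiors of faces. The interior of $N_0$ minus the needles is a supported domain.

**Attaching copies of $G$.** For each needle take a copy of $G$. Move it by an isometry so that the axis of its fourth end continues the needle, with the top of that box facing the needle's exit face across a short gap.

Join the two faces by a thin triangular prism around this line, and delete the line from the prism. Make identifications only along the two bases of the prism.

The resulting domain $U$ is supported. At an edge or vertex of a base, use the line containing a base edge. On the sides of the prism, use segments in the side faces. Along the deleted line, use that line.

Let $N_1\subset U$ be $N_0$ minus a thin boundary collar and thin tubes about the needles. Attaching a 2-handle along a meridian of each tube recovers $N_0$, up to homeomorphism. Each such meridian is joined to the fourth boundary circle of the corresponding $P'$ by an annulus. This annulus runs through the prism and arrives from $z>0$. We choose these annuli pairwise disjoint, with interiors missing $N_1$ and the surfaces $P'$.

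**Closing up.** Apply Theorem B to the union of $N_1$, these annuli, and all the surfaces $P'$, $\mathcal A$, $Q_1$ and $Q_2$. A neighbourhood of this compact set embeds in a closed oriented projective manifold.

For each modified end, cross-glue $Q_1$ and $Q_2$ using $\gamma$. The annulus $\mathcal A$ arrives at $Q_1$ from inside the regular neighbourhood, and leaves $Q_2$ towards the outside. So it closes up to an embedded torus $T$.

The annulus $\mathcal A$ develops onto a fundamental domain for $\gamma$ in $\{z=0\}\setminus\{p_\gamma\}$. Hence $T$ has the same projective neighbourhood as the torus $\{z=0\}$ in the Hopf manifold
$$H=(\mathbb R^3\setminus\{p_\gamma\})/\langle\gamma\rangle .$$
That torus divides $H$ into two solid tori $H^\pm=\{\pm z\ge0\}$.

Cross-glue each $T$ with this torus in a separate copy of $H$. We obtain a closed oriented projective manifold, in which $H^+$ is attached to the side of $T$ from which $P'$ arrives.

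The circle $P'\cap T$ lifts to a closed curve in the simply connected set $\{z\ge0\}\setminus\{p_\gamma\}$. By Dehn's lemma, it bounds a properly embedded disc in $H^+$.

Thus three boundary circles of each $P'$ are capped by disjoint discs, and $P'$ becomes a disc. With the connecting annuli, these give disjoint embedded discs attached to $N_1$ along the meridians of its tunnels. A regular neighbourhood of $N_1$ together with these discs is homeomorphic to $N_0$.

Let $M$ be the component containing this copy of $N_0$. The sphere $\partial N_0$ exhibits $M$ as $N\#N'$ for a closed orientable 3-manifold $N'$. ∎
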